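\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathptmx}
\usepackage[colorlinks=true]{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}
\newtheorem{dfn}[lem]{Definition}

\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\kr}{Ker}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tcof}{tcof}
\DeclareMathOperator{\BB}{Bar}
\newcommand{\bb}{\mathbb}
\newcommand{\cc}{\mathcal}
\newcommand{\fr}{\mathfrak}
\newcommand{\one}{\mathbf 1}
\newcommand{\Fl}{\bb F_\ell}
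\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Computing the homology of simply laced groups made discrete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We enlarge the range of degrees in which the Friedlander--Milnor conjecture is known for simply laced groups.
The main tool is a Euclidean algorithm for the first homology of $\GL_n$ with coefficients in the tensor square of the
Steinberg module. It implies that $H_d(\GL_n(F),\GL_{n-1}(F);\bb Z/\ell)=0$ for $d<2n$, for every algebraically closed
field $F$ and every prime $\ell$. This range is optimal, and it gives the conjecture for $\GL_n$ and $\SL_n$ in degrees
at most $2n$. We then turn to groups which belong to no stable family, and prove Milnor's conjecture in degrees at most six
for the simply connected complex groups of types $E_6$, $E_7$ and $E_8$.
\end{abstract}

\maketitle
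\thispagestyle{empty}
\pagestyle{plain}

\section{Introduction}

A Lie group $G$ has two classifying spaces: the usual space $BG$ and the classifying space $BG^\delta$ of the underlying
discrete group. Milnor~\cite{Mil} conjectured that they have the same homology with finite coefficients. Friedlander's
version~\cite{FM} concerns an algebraic group $G$ over an algebraically closed field $F$ and a prime $\ell$ invertible in $F$.
It predicts that the comparison map
   \begin{equation}\label{comparison}
    H^d_{\textrm{\'et}}(BG;\Fl)\longrightarrow H^d(G(F);\Fl)
   \end{equation}
is bijective for all $d$. The conjecture holds for tori, but it is open already for $\SL_2$ (see~\cite{Fr}).

Suslin~\cite{Su1,Su2} proved the conjecture for the stable group $\GL$. Thus every homological stability theorem for
$\GL_n(F)$ establishes it in a range of degrees. Over an infinite field the relative group
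$H_d(\GL_n(F),\GL_{n-1}(F);\bb Z)$ vanishes for $d<n$ and equals $K_n^M(F)$ for $d=n$~\cite{NS}. For algebraically closed
fields and finite coefficients, Galatius, Kupers and Randal-Williams~\cite{GKRW} extended the vanishing range to $d<5n/3$.
The conjecture predicts the range $d<2n$, and the top Chern class shows that no larger range is possible. In
Theorem~\ref{stability} we prove this prediction. It follows that \eqref{comparison} is bijective for $\GL_n$ and $\SL_n$
whenever $d\leq 2n$ (see Corollary~\ref{linear}).

Let us explain where the difficulty lies. For $n=2$ the essential point is the theorem of Dupont and Sah~\cite{DS} that the
pre-Bloch group of an algebraically closed field is divisible. They derive the distribution relation for the dilogarithm from
the five-term relation by induction on the degree of a rational function (see also Wojtkowiak~\cite{Woj}). By~\cite{GKRW},
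the role of the pre-Bloch group in rank $n$ is played by $H_1(\GL_n(F);\St\otimes\St)$. Charlton, Radchenko and
Rudenko~\cite{CRR} related the module $\St\otimes\St$ to multiple polylogarithms. Kupers, Rudenko and Sierra~\cite{KRS}
found the higher analogues of the five-term relation, which they call decomposition relations. These two papers work with rational
coefficients, where divisibility cannot be seen. In Sections~\ref{bases} and~\ref{integrals} we establish the integral
forms of their constructions that we need.

The central step is taken in Section~\ref{euclid}. We show that two successive decomposition relations lower the
degree of any polynomial family of generators (see Theorem~\ref{curves}). This yields distribution relations in every
rank, and hence divisibility. A comparison of bar constructions in Section~\ref{general} converts divisibility into stability.

Exceptional groups have no stable range, and a different argument is required for them. In Section~\ref{laced} we
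combine the result for $\SL_n$ with the Tits building. The contributions of the subgroups $\SL_2$ in degrees five and
six remain unknown, but they cancel along the Dynkin diagram. This proves Milnor's conjecture in degrees at most six for
all simply connected, simply laced simple complex groups other than $\SL_2$, and in particular in types $E_6$, $E_7$ and $E_8$
(see Theorem~\ref{exceptional}). The conjecture in all degrees is not proved here for any simple group.

\subsubsection*{Notation.}
The following symbols keep their meaning in all sections.
\vspace{0.08in}

\begin{tabular}{l|l}
$F$ and $\ell$ & an infinite field and a prime number\\
$V$ and $V^*$ & an $F$-vector space of dimension $n$ and its dual\\
$e_1,\ldots,e_n$ & the standard basis of $F^n$; we also set $e_0=0$\\
$\la v\ra$ & the line spanned by a non-zero vector $v$\\
$\St$ & the Steinberg module with integer coefficients\\
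$\star$ & the shuffle product of tensors, taken without signs\\
$\Gamma[x]$ and $\Gamma^+[x]$ & the divided power algebra over $\bb Z$ and its augmentation ideal
\end{tabular}
\vspace{0.08in}

A tuple $x\in F^n$ is identified with the functional $e_i\mapsto x_i$, and $\one=(1,\ldots,1)$. A chain complex is
{\it $c$-connective\/} if its homology vanishes in degrees less than $c$.

\section{The double Steinberg module and its bases}\label{bases}

The aim of this section is to describe $\St(V)\otimes\St(V)$ in terms of a chosen non-zero functional on $V$.
All relations used later come from comparing the descriptions attached to different functionals.

\begin{dfn}
A {\it word\/} in $V$ is a formal tensor $L_1\otimes\cdots\otimes L_n$ of lines, called its {\it letters}, such that
$V=L_1\oplus\cdots\oplus L_n$. Let $T(V)$ be the free Abelian group on words, with $T(0)=\bb Z$. For distinct lines $L,L'$
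spanning a plane $P$ put
   $$\mu(L\otimes L')=(P,L')-(P,L).$$
This lies in the free Abelian group on pairs consisting of a plane and a line in it. Let $\mu_i$ apply $\mu$ in the
positions $i,i+1$, and set
   $$S(V)=\bigcap_{1\leq i<n}\kr\mu_i\subset T(V).$$
\end{dfn}

The map $\mu$ is the product $\St(L)\otimes\St(L')\to\St(P)$, so $S(V)$ is the top homology of the bar complex of the Steinberg
monoid of Miller, Nagpal and Patzt~\cite{MNP}. We use the following two results.

\begin{thm}\label{known}
$(1)$ {\rm(\cite[Theorem~1.5]{MPW})} There is an isomorphism of $\GL(V)$-modules $S(V)\cong\St(V)\otimes\St(V)$.

$(2)$ {\rm(\cite[Theorem~C]{GKRW})} The coinvariants $(\St(V)\otimes\St(V))_{\GL(V)}$ are infinite cyclic.
\end{thm}

As $\mu$ is antisymmetric, the shuffle product restricts to an associative and commutative product
$S(V_1)\otimes S(V_2)\to S(V_1\oplus V_2)$. A product with $V_1,V_2\neq0$ is called {\it decomposable}.

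For linearly independent vectors $v_1,\ldots,v_k$ define $m(\emptyset)=1$ and
   \begin{equation}\label{recursion}
    m(v_1,\ldots,v_k)=\sum_{i=1}^k m(v_1,\ldots,\widehat{v_i},\ldots,v_k)\otimes\big(\la v_i-v_{i+1}\ra-\la v_i-v_{i-1}\ra\big).
   \end{equation}
Here $v_{k+1}=0$, and the term $\la v_i-v_{i-1}\ra$ is omitted for $i=1$. This is Goncharov's formula~\cite{Gon} for the differential
of an iterated integral. Elements of this kind in $\St\otimes\St$ were introduced in~\cite{CRR}.

\begin{lem}\label{coxeter}
The element $m(v_1,\ldots,v_k)$ belongs to $S(Fv_1\oplus\cdots\oplus Fv_k)$, and the sum of its coefficients is $1$.
Each of its words begins with some $\la v_i\ra$. Its only word having no letter $\la v_i-v_j\ra$, $1\leq i<j\leq k$, is
$\la v_1\ra\otimes\cdots\otimes\la v_k\ra$, and this word has coefficient $1$.
\end{lem}

\begin{proof}
Everything follows at once from~\eqref{recursion} by induction, except for the vanishing of $\mu_{k-1}$. Apply~\eqref{recursion}
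twice and collect the terms in which two given vectors $a,b$ have been removed. If $a,b$ are not neighbours, the last two
letters form a symmetric tensor, which is killed by $\mu$. Otherwise let $p,a,b,q$ be consecutive and write $(ab)$ for $\la a-b\ra$.
The last two letters form the tensor
   $$\big((aq)-(ap)\big)\otimes\big((bq)-(ab)\big)+\big((bq)-(bp)\big)\otimes\big((ab)-(ap)\big),$$
where all terms containing $p$ are absent if $a=v_1$. It is the sum of the symmetric tensor $-(ap)\otimes(bq)-(bq)\otimes(ap)$ and of
   $$(aq)\otimes(bq)+(bq)\otimes(ab)-(aq)\otimes(ab),\qquad (bp)\otimes(ap)+(ap)\otimes(ab)-(bp)\otimes(ab).$$
Each of the last two expressions involves three coplanar lines and is killed by $\mu$.
\end{proof}

The next theorem is an integral form of the expansion which underlies the decomposition relations of~\cite{KRS}.

\begin{thm}\label{basis}
Let $h\in V^*\setminus0$. The maps $s\mapsto s\star m(v_1,\ldots,v_k)$ define an isomorphism
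   $$\theta:\bigoplus_{(W;v_1,\ldots,v_k)}S(W)\xrightarrow{\ \cong\ }S(V).$$
The sum runs over the decompositions $V=W\oplus Fv_1\oplus\cdots\oplus Fv_k$ with $h(W)=0$ and $h(v_i)=1$ for all $i$.
The component of $\theta^{-1}(m)$ at $(0;v_1,\ldots,v_n)$ is the coefficient of $\la v_1\ra\otimes\cdots\otimes\la v_n\ra$ in $m$.
\end{thm}

\begin{proof}
Call a line {\it null\/} if it lies in $\kr h$. Every other line contains a unique vector $v$ with $h(v)=1$. Let $\pi$ be the
projection of $T(V)$ which keeps the words whose null letters all precede the non-null ones. Its image is
$\bigoplus T(W)$, the sum being indexed as in the statement. The conditions $\mu_i=0$ for $i<n-k$ show that $\pi$
maps $S(V)$ into $\bigoplus S(W)$.

The letters $\la v_i-v_j\ra$ are null. By Lemma~\ref{coxeter}, a word of $m(v_1,\ldots,v_k)$ containing such a letter begins with
a non-null letter, and so $\pi$ kills all its shuffles. Therefore $\pi\theta$ is the identity.

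It remains to show that $\pi$ is injective on $S(V)$. Let $0\neq m\in S(V)$ with $\pi(m)=0$. Among the words of $m$ with the
largest number of non-null letters, choose one with the fewest inversions. By an inversion we mean a non-null letter standing
somewhere before a null one. This word has adjacent letters $L\otimes N$ with $L$ non-null and $N$ null, and $N$ is the only null line in $P=L+N$.
Fix the other letters, and let $c(L',L'')$ be the coefficient in $m$ of the word with $L',L''\subset P$ in these two positions.
The coefficient of $(P,L)$ in the corresponding equation $\mu_i(m)=0$ gives
   $$\sum_{L'}c(L',L)=\sum_{L''}c(L,L'').$$
By maximality this reads $c(N,L)=c(L,N)$. The left hand side is zero by minimality, a contradiction.
\end{proof}

\begin{cor}\label{basiscor}
The following statements hold.

$(1)$ Let $P_h\subset\GL(V)$ be the stabilizer of $h\neq0$. Then $S(V)\cong\bigoplus_{j=0}^{n-1}\Ind_{\GL_j(F)}^{P_h}S(F^j)$ as $P_h$-modules.

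$(2)$ If $v_1,\ldots,v_n$ is a basis, then $m(v_1,\ldots,v_j)\star m(v_{j+1},\ldots,v_n)$ is the sum of the elements $m(u)$, where $u$ runs over
the shuffles of the two sequences.

$(3)$ The sum of coefficients is an isomorphism $S(V)_{\GL(V)}\to\bb Z$.
\end{cor}

\begin{proof}
(1) The group $P_h$ permutes the indices with $\dim W=j$ transitively, with stabilizer $\GL(W)$.

(2) Take $h$ with $h(v_i)=1$ for all $i$. By Lemma~\ref{coxeter} both sides have the same image under $\pi$.

(3) The map is onto by Lemma~\ref{coxeter}, and its source is infinite cyclic by Theorem~\ref{known}.
\end{proof}

\section{Integrals and the first homology group}\label{integrals}

We now use the bases of Section~\ref{bases} to study $H_1(\GL(V);S(V))$. Modulo classes coming from smaller ranks,
this group is generated by formal integrals of elements of $S(V)$ between two points of $V^*$.

\begin{dfn}
For $n\geq1$ let $I(V)$ be the kernel of the augmentation $\bb Z[V^*\setminus0]\to\bb Z$, and put $Q_n=(I(V)\otimes S(V))_{\GL(V)}$.
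The class of $((h')-(h))\otimes m$ is denoted by $\int_h^{h'}m$. Let $\cc G_n=\cc G_n(F)$ be the quotient of $Q_n$ by the integrals of
decomposable elements. Set
   $$m_n=m(e_1,\ldots,e_n),\qquad [x]=\int_\one^x m_n\in\cc G_n\quad\text{for }x\in F^n\setminus0.$$
\end{dfn}

For a word $w=\la a_1\ra\otimes\cdots\otimes\la a_n\ra$ and functionals $x,y$ we write
$x(w)/y(w)$ for the tuple with entries $x(a_i)/y(a_i)$. It is non-zero if $x\neq0$, because the $a_i$ form a basis. A prime on
a sum over words means that words giving a zero denominator are omitted.

\begin{lem}\label{relations}
If $m=\sum_w b_ww\in S(V)$, then in $\cc G_n$
   \begin{equation}\label{expand}
    \int_h^{h'}m={\sum_w}'\,b_w\,[h'(w)/h(w)].
   \end{equation}
In particular, if we write $m_n=\sum_wc_ww$, then
   \begin{equation}\label{decomp}
    [x]-[y]={\sum_w}'\,c_w\,[x(w)/y(w)],\qquad x,y\in F^n\setminus0.
   \end{equation}
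Moreover, for $x\neq0$ and $0<j<n$ the sum of the elements $[u]$ over all shuffles $u$ of $(x_1,\ldots,x_j)$ and $(x_{j+1},\ldots,x_n)$ is zero.
\end{lem}

\begin{proof}
Expand $m$ by Theorem~\ref{basis}. The terms with $W\neq0$ are decomposable. If $h(v_i)=1$ for all $i$, then
$\int_h^{h'}m(v_1,\ldots,v_n)=[h'(v_1),\ldots,h'(v_n)]$ by invariance. This proves~\eqref{expand}, and~\eqref{decomp} is the case of
$\int_y^xm_n$. The last assertion follows from Corollary~\ref{basiscor}(2).
\end{proof}

Formula~\eqref{decomp} is the decomposition relation of~\cite{KRS}. For $n=2$ it is the five-term relation.

\begin{prop}\label{firsthomology}
For every $n\geq1$ there is an exact sequence
   $$\bigoplus_{j<n}H_1(\GL_j(F);S(F^j))\longrightarrow H_1(\GL_n(F);S(F^n))\longrightarrow\cc G_n\longrightarrow0.$$
\end{prop}

\begin{proof}
Direct sums of functionals and shuffle products make
   $$A=\bigoplus_{n\geq0}\big(\bb Z[(F^n)^*]\otimes S(F^n)\big)_{\GL_n(F)}$$
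a commutative graded ring. Let $x_j$ and $z_j$ be the classes of $(0)\otimes m_j$ and $(\one)\otimes m_j$. By Corollary~\ref{basiscor} the
products $x_jz_k$ form a basis of $A$, and both sequences multiply as divided powers. So $A=\Gamma[x]\otimes\Gamma[z]$ is the divided power
algebra on $\bb Zx\oplus\bb Zz$. Setting $y=z-x$, we also have $A=\Gamma[y]\otimes\Gamma[z]$.

The submodules $\kr(\bb Z[V^*]\to\bb Z)$ and $\bb Z[V^*\setminus0]$ are direct summands of $\bb Z[V^*]$, both complementary to $\bb Z\cdot(0)$.
Tensoring them with $S(V)$ and taking coinvariants therefore gives ideals $\fr a$ and $\fr b$ of $A$. They are the kernels of the
maps $A\to\Gamma[x]$ which fix $x$ and are induced by $z\mapsto x$ and $z\mapsto0$, respectively. Hence
   $$\fr a=\Gamma^+[y]\otimes\Gamma[z],\qquad\fr b=\Gamma[y]\otimes\Gamma^+[z],$$
and multiplication is an isomorphism $\fr a\otimes_A\fr b\to\fr a\cap\fr b$.

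Tensor $0\to I(V)\to\bb Z[V^*\setminus0]\to\bb Z\to0$ with $S(V)$. By Shapiro's lemma we get an exact sequence
   $$H_1(P_h;S(V))\to H_1(\GL(V);S(V))\to Q_n\xrightarrow{\ \partial\ }(\fr a\cap\fr b)_n\to0.$$
Its first term is computed by Corollary~\ref{basiscor}(1). If $h_2\neq0$, then $(h_1,h_2)\neq0$ for all $h_1$. So the product on
$\fr a\otimes_A\fr b$ lifts to a map $\beta:\fr a\otimes_A\fr b\to\bigoplus_nQ_n$, whose image is spanned by the elements
   $$\int_{(h_1,h_2)}^{(h_1',h_2)}s_1\star s_2,\qquad s_i\in S(V_i),\quad h_2\neq0.$$
Since $\partial\beta$ is an isomorphism, $\kr\partial$ is isomorphic to the cokernel of $\beta$.

Finally, let $V_1,V_2\neq0$. Any two non-zero functionals on $V_1\oplus V_2$ are joined by a chain of steps, each of which changes
one component while the other is non-zero. So $\im\beta$ is the span of all integrals of decomposable elements, and the cokernel of $\beta$ is
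$\bigoplus_n\cc G_n$.
\end{proof}

\section{A Euclidean algorithm for integrals}\label{euclid}

The previous section reduces the divisibility of the first homology to that of the groups $\cc G_n$. Here we compute the class $[x]$
for a tuple $x$ of polynomials in one variable. Divisibility will follow by applying the answer to the polynomials $t^\ell-c$.

\subsection{Symbols}

Let $k$ be an algebraically closed field and $K=k(t)$. Let $D$ be the free Abelian group on the set $k$, and let
$\delta:K^\times\to D$ take a function to its divisor on the affine line. Put $\delta(0)=0$. We write $\equiv$ for congruence in $D^{\otimes n}$ modulo
shuffle products of tensors of positive length.

All letters of $m_n$ belong to the set $\Phi$ of lines $\la e_i-e_j\ra$, $0\leq i<j\leq n$. We represent such a line by a vector
$a=\pm(e_i-e_j)$; nothing below depends on the sign. Given a function $\xi:\Phi\to D$, let $\xi_*m_n\in D^{\otimes n}$ be obtained by
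applying $\xi$ to every letter. The {\it symbol\/} of $r\in K^n$ is $\Lambda(r)=(\delta\circ r)_*m_n$. By~\eqref{recursion},
   \begin{equation}\label{symbol}
    \Lambda(r)=\sum_{i=1}^{n-1}\big(\Lambda(r^{(i)})-\Lambda(r^{(i+1)})\big)\otimes\delta(r_i-r_{i+1})+\Lambda(r^{(n)})\otimes\delta(r_n),
   \end{equation}
where the superscript $(i)$ means that the $i$-th entry is omitted.

The following lemma is an algebraic form of the path independence of iterated integrals. We need it over $\bb Z$ and without
any general position assumption.

\begin{lem}\label{path}
Let $x,y\in K^n$. Define $\xi,\eta:\Phi\to D$ by
   $$\xi(a)=\begin{cases}\delta(x(a)),&x(a)\neq0,\\ \delta(y(a)),&x(a)=0,\end{cases}\qquad
     \eta(a)=\begin{cases}\delta(y(a)),&y(a)\neq0,\\ \delta(x(a)),&y(a)=0.\end{cases}$$
Then ${\sum}'_wc_w\Lambda(x(w)/y(w))\equiv\xi_*m_n-\eta_*m_n$.
\end{lem}

\begin{proof}
If $y(a)\neq0$, put $r_a=x(a)/y(a)$ and let $\bar a$ be the basis element $(r_a)$ of the free Abelian group $\bb Z[K]$. If $y(a)=0$, put $\bar a=0$.
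Note that $\xi(a)-\eta(a)$ equals $\delta(r_a)$ in the first case and $0$ in the second. Extend $\Lambda$ multilinearly to tuples in $\bb Z[K]$.
For a tensor $w=a_1\otimes\cdots\otimes a_j$ of independent letters from $\Phi$ set $\Psi(w)=\Lambda(\bar a_1,\ldots,\bar a_j)$. We have to compute $\Psi(m_n)$.

For distinct $a,b\in\Phi$ define
   $$\phi(a,b)=(\bar b-\bar a)\otimes\delta(r_a-r_b)+\bar b\otimes\eta(a)-\bar a\otimes\eta(b)\in\bb Z[K]\otimes D,$$
where the first term is omitted if $y(a)y(b)=0$. We claim that $\phi$ vanishes on the kernel of $\mu$. A plane contains at most three lines
from $\Phi$, and $\phi$ is antisymmetric. So it is enough to show that $\phi(a,b)+\phi(b,c)+\phi(c,a)=0$ when $a+b+c=0$. There are three cases.

If $y$ vanishes on $a,b,c$, then all terms are zero.

If $y(c)=0\neq y(a)$, then $y(b)=-y(a)$ and $r_a-r_b=-x(c)/y(a)$. Hence $\phi(a,b)=(\bar b-\bar a)\otimes\eta(c)$, both sides being zero when
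$x(c)=0$. The other two terms are $-\bar b\otimes\eta(c)$ and $\bar a\otimes\eta(c)$.

If $y$ vanishes on none of $a,b,c$, consider $\Delta=x(a)y(b)-x(b)y(a)$, which is invariant under cyclic permutations of $a,b,c$. For $\Delta=0$ we have
$\bar a=\bar b=\bar c$ and $\phi(a,b)=\bar a\otimes(\eta(a)-\eta(b))$. For $\Delta\neq0$ we have
   $$\phi(a,b)=\bar b\otimes(\delta(\Delta)-\eta(b))-\bar a\otimes(\delta(\Delta)-\eta(a)).$$
In both situations the cyclic sum is zero. This proves the claim.

For $i<j$ write $\phi(a_i,a_{i+1})=\sum u\otimes d$ and put
   $$\phi_i(w)=\sum\Lambda(\bar a_1,\ldots,\bar a_{i-1},u,\bar a_{i+2},\ldots,\bar a_j)\otimes d.$$
When we sum over $i$, the terms containing $\eta$ telescope. By~\eqref{symbol} the remaining terms add up to
$\Psi(w)-\Psi(w^{(j)})\otimes(\xi(a_j)-\eta(a_j))$. This is also true if $y$ vanishes on some letter of $w$, since then both expressions are zero. Thus
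   $$\sum_{i<j}\phi_i(w)=\Psi(w)-\Psi(w^{(j)})\otimes\xi(a_j)+\Psi(w^{(1)})\otimes\eta(a_1).$$

Now let $m$ be a combination of tensors of length $j\geq1$ which is killed by all $\mu_i$, and write $m=\sum_am'_a\otimes a=\sum_aa\otimes m''_a$.
The elements $m'_a$ and $m''_a$ are again killed by all $\mu_i$. By the claim $\phi_i(m)=0$, and so
   $$\Psi(m)=\sum_a\Psi(m'_a)\otimes\xi(a)-\sum_a\Psi(m''_a)\otimes\eta(a).$$
Sorting shuffles by their last letter, we see that the same recursion is satisfied by
   $$\Psi'(w)=\sum_{i=0}^j(-1)^i\big(\eta(a_i)\otimes\cdots\otimes\eta(a_1)\big)\star\big(\xi(a_{i+1})\otimes\cdots\otimes\xi(a_j)\big).$$
Both maps take the empty tensor to $1$, and hence $\Psi(m_n)=\Psi'(m_n)$. Modulo shuffle products only the terms $i=0$ and $i=n$ remain. The first is
$\xi_*m_n$. The second is the image of $\eta_*m_n$ under the antipode of the shuffle algebra, and so it is congruent to $-\eta_*m_n$.
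\end{proof}

\subsection{Integrals along polynomial curves}

Suppose now that $k$ is a subfield of $F$ and that $t\in F$ is transcendental over $k$. Let $\cc C(k)\subset\cc G_n(F)$ be the subgroup generated by the
elements $[c]$, $c\in k^n\setminus0$. Define
   $$J:D^{\otimes n}\to\cc G_n(F),\qquad J(\rho_1\otimes\cdots\otimes\rho_n)=[t-\rho_1,\ldots,t-\rho_n].$$
By Lemma~\ref{relations} the map $J$ kills shuffle products.

\begin{thm}[Euclidean algorithm]\label{curves}
For every non-zero $x\in k[t]^n$ the element $[x]-J\Lambda(x)$ belongs to $\cc C(k)$.
\end{thm}

\begin{proof}
For non-zero $x\in K^n$ let $E(x)$ be the class of $[x]-J\Lambda(x)$ modulo $\cc C(k)$. We first show that
   \begin{equation}\label{step}
    E(x)={\sum_w}'\,c_w\,E(x(w)/y(w))
   \end{equation}
in each of the following cases:
\begin{enumerate}
\item[(a)] $y\in k^n\setminus0$;
\item[(b)] all $x_i$ are non-zero and $y_i=t-\rho_i$ with $\rho_i\in k$.
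\end{enumerate}
In both cases $x(a)=0$ implies $y(a)\in k$. So $\xi=\delta\circ x$ and $\xi_*m_n=\Lambda(x)$. In view of~\eqref{decomp} and Lemma~\ref{path},
it suffices to check that $[y]-J(\eta_*m_n)\in\cc C(k)$.

In case (a) every word has a letter $a$ with $y(a)\in k^\times$, and for this letter $\eta(a)=0$. Thus $\eta_*m_n=0$, while $[y]\in\cc C(k)$.

In case (b) we show by induction on $n$ that $\eta_*m_n=\rho_1\otimes\cdots\otimes\rho_n$, so that $J(\eta_*m_n)=[y]$. Expand $\eta_*m_n$ as in~\eqref{symbol}.
If $\rho_i\neq\rho_{i+1}$, then $\eta(e_i-e_{i+1})=0$. If $\rho_i=\rho_{i+1}$, then the coefficient of $\eta(e_i-e_{i+1})$ is zero by induction. Only the last term
is left, and $\eta(e_n)=\rho_n$. This establishes~\eqref{step}.

We prove that $E(x)=0$ by induction on the largest degree $d$ of an entry of $x$. If $d=0$, then $[x]\in\cc C(k)$ and $\Lambda(x)=0$. Let $d\geq1$.
Apply (a), taking for $y_i$ the coefficient of $t^d$ in $x_i$. Whenever $y(a)\neq0$, the polynomial $x(a)/y(a)$ is monic of degree $d$. So we may assume that
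all $x_i$ are monic of degree $d$.

Now apply (b), taking for $\rho_i$ a root of $x_i$. Every entry on the right hand side of~\eqref{step} is of the form
   $$\frac{x_i}{t-\rho_i}\qquad\text{or}\qquad\frac{x_i-x_j}{\rho_j-\rho_i}\quad(\rho_i\neq\rho_j).$$
These are polynomials of degree less than $d$, which completes the induction.
\end{proof}

\subsection{Divisibility}

We can now prove the main result of this section.

\begin{thm}\label{divisible}
Let $F$ be algebraically closed of infinite transcendence degree over its prime field. Then $\cc G_n(F)$ and
$H_1(\GL_n(F);\St\otimes\St)$ are divisible for all $n\geq1$.
\end{thm}

\begin{proof}
By Proposition~\ref{firsthomology} and induction on $n$ it is enough to show that $\cc G_n/\ell=0$ for each prime $\ell$.

Let $k\subset F$ be an algebraically closed subfield, let $s\in F\setminus k$ and $\rho_1,\ldots,\rho_n\in k$. Choose $t\in F$ with $t^\ell=s-\rho_1$ and put
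$x_i=s-\rho_i=t^\ell+\rho_1-\rho_i$. The differences $x_i-x_j$ are constants, so~\eqref{symbol} gives
$\Lambda(x)=\delta(x_1)\otimes\cdots\otimes\delta(x_n)$. This is divisible by $\ell$ because $x_1=t^\ell$. By Theorem~\ref{curves},
   $$[s-\rho_1,\ldots,s-\rho_n]\in\ell\cc G_n+\cc C(k).$$
Applying Theorem~\ref{curves} again, with $s$ as the variable, we get $[x]\in\ell\cc G_n+\cc C(k)$ for every non-zero $x\in k[s]^n$.

The group $\Aut(F/k)$ acts on $\cc G_n$ by $\alpha[x]=[\alpha x]$. It fixes $\cc C(k)$ pointwise and is transitive on $F\setminus k$. Therefore the class of $[x(s)]$ in
$\cc G_n/\ell$ does not depend on $s\in F\setminus k$.

Call $x\in F^n$ {\it generic\/} if its entries are algebraically independent over the prime field. Taking for $k$ the algebraic closure of the field generated by
$n-1$ of the entries, we see that two generic tuples differing in one entry have the same class in $\cc G_n/\ell$. Any two generic tuples can be
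changed, one entry at a time, into a third which is independent of both. So all generic tuples have the same class $\gamma\in\cc G_n/\ell$.

Take $x,y\in F^n$ whose $2n$ entries are algebraically independent. No word is omitted in~\eqref{decomp}, and all tuples occurring there are generic. Since
$\sum_wc_w=1$ by Lemma~\ref{coxeter}, we obtain $\gamma-\gamma=\gamma$. Thus $\gamma=0$.

Finally, consider an arbitrary generator $\int_h^{h'}m$ with $m\in S(F^n)$. Choose $h''$ whose entries are algebraically independent over a finitely
generated field of definition of $h$, $h'$ and the letters of $m$. By~\eqref{expand} both $\int_h^{h''}m$ and $\int_{h'}^{h''}m$ are combinations of
classes of generic tuples. So their difference $\int_h^{h'}m$ vanishes in $\cc G_n/\ell$.
\end{proof}

\section{Optimal stability for general linear groups}\label{general}

The purpose of this section is to pass from Theorem~\ref{divisible} to the homology of $\GL_n(F)$ with constant coefficients. Following~\cite{GKRW},
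we treat all ranks at once as a graded $E_\infty$-algebra.

We work with chain complexes $X=(X(n))_{n\geq0}$ carrying an additional grading by rank. Block sum makes
$R_{\bb Z}=(C_*(B\GL_n(F);\bb Z))_{n\geq0}$ an augmented $E_\infty$-algebra. Collapsing each $B\GL_n(F)$ to a point gives a map to
$N_{\bb Z}=\bb Z[\sigma]$, where $\sigma$ has rank $1$ and degree $0$. Multiplication by the class $\sigma$ of a point of $B\GL_1(F)$ is the stabilization map.
We denote by $\BB$ the bar construction. It is the suspension functor on augmented $E_\infty$-algebras, and so it preserves pushouts. All tensor products are derived.

The reduced double bar construction is the double suspension of the derived $E_2$-indecomposables. Thus the computation of $E_2$-homology
in~\cite{GKRW} (see Section~1.2 there) reads as follows.

\begin{thm}[Galatius--Kupers--Randal-Williams]\label{gkrw}
For $n\geq1$ there are isomorphisms
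   $$H_d\big((\BB^2R_{\bb Z})(n)\big)\cong H_{d-2n}(\GL_n(F);\St\otimes\St).$$
The ring $\bigoplus_{n\geq0}H_{2n}((\BB^2R_{\bb Z})(n))$ is a divided power algebra on one generator of rank $1$.
\end{thm}

Let $R$ and $N$ be the reductions of $R_{\bb Z}$ and $N_{\bb Z}$ modulo $\ell$. Say that a graded complex $X$ has {\it order $c$\/} if $X(n)$ is
$(2n+c)$-connective for every $n\geq1$.

\begin{lem}\label{bar}
Let $A$ be a graded $E_\infty$-algebra with $A(0)=\Fl$, and let $c\geq0$. If $\BB A$ has order $c+1$, then $A$ has order $c$.
\end{lem}

\begin{proof}
The cofibre of $A(n)[1]\to(\BB A)(n)$ has a finite filtration by sums of complexes $A(n_1)\otimes\cdots\otimes A(n_p)[p]$ with $p\geq2$, $n_i\geq1$ and $\sum n_i=n$.
By induction on $n$ these are $(2n+c+2)$-connective. Hence $A(n)[1]$ is $(2n+c+1)$-connective.
\end{proof}

\begin{thm}[Stability]\label{stability}
Let $F$ be an algebraically closed field and $\ell$ a prime. Then
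   $$H_d(\GL_n(F),\GL_{n-1}(F);\Fl)=0\qquad\text{for all }n\geq1\text{ and }d<2n.$$
For $n\geq2$ the same holds for the pair $(\SL_n(F),\SL_{n-1}(F))$.
\end{thm}

\begin{proof}
Any extension field of $F$ is a filtered union of finitely generated $F$-algebras, each of which retracts onto $F$. So extending the field
is injective on relative homology, and we may assume that $F$ has infinite transcendence degree.

The homology of $\BB^2N_{\bb Z}$ is a divided power algebra on a class of rank $1$ and degree $2$. The map $\BB^2R_{\bb Z}\to\BB^2N_{\bb Z}$ is an isomorphism
on $H_2$ in rank $1$. Being multiplicative, it is an isomorphism on $H_{2n}$ in each rank $n$ by Theorem~\ref{gkrw}. Furthermore,
$H_{2n+1}((\BB^2R)(n))=0$ by Theorems~\ref{divisible} and~\ref{gkrw} and the universal coefficient theorem. Hence the cofibre $M$ of $\BB^2R\to\BB^2N$ has order $3$, and $M(0)=0$.

Put $C=N\otimes_R\Fl$. Then $\BB^2C\simeq\BB^2N\otimes_{\BB^2R}\Fl$, and its part of positive rank is $M\otimes_{\BB^2R}\Fl$. Since $\BB^2R$ has order $0$,
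it follows that $\BB^2C$ has order $3$. Applying Lemma~\ref{bar} twice, we find that $C$ has order $1$.

The $R$-module $N$ has an increasing filtration with layers $R\otimes C(j)$, $j\geq0$, where $C(j)$ is placed in rank $j$. Indeed, map the free module on the part of lowest rank
to $N$, pass to the cofibre and repeat; the functor $-\otimes_R\Fl$ identifies the generators. Now take cofibres of multiplication by $\sigma$. For $n\geq1$ we have $(N/\sigma)(n)\simeq0$,
and so $(R/\sigma)(n)[1]$ has a filtration with layers
   $$(R/\sigma)(n-j)\otimes C(j),\qquad 1\leq j\leq n.$$
We have $(R/\sigma)(0)=\Fl$. By induction on $n$ the layers are $(2n+1)$-connective, and so $(R/\sigma)(n)$ is $2n$-connective. This is the assertion for $\GL_n$.

For $\SL_n$ consider the spectral sequence
   $$H_p\big(F^\times;H_q(\SL_n(F),\SL_{n-1}(F);\Fl)\big)\Longrightarrow H_{p+q}(\GL_n(F),\GL_{n-1}(F);\Fl).$$
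Each $\GL_j(F)$ is generated by $\SL_j(F)$ and the centre, so $F^\times$ acts trivially on $H_*(\SL_j(F);\Fl)$. The relative homology is therefore an extension of two
trivial modules, and $F^\times$ acts on it through a group of exponent $\ell$. As $F^\times$ is divisible, this action is trivial too. Thus the lowest non-zero
relative group for $\SL_n$ survives, and the assertion follows.
\end{proof}

\begin{cor}\label{linear}
Let $F$ be algebraically closed and let $\ell$ be invertible in $F$. For $G=\GL_n$ and $G=\SL_n$ the map~\eqref{comparison} is an isomorphism whenever $d\leq2n$.
\end{cor}

\begin{proof}
The source of~\eqref{comparison} is $\Fl[c_1,\ldots,c_n]$ for $\GL_n$ and $\Fl[c_2,\ldots,c_n]$ for $\SL_n$, where $c_i$ has degree $2i$. By~\cite{Su1,Su2} we have
$H^*(\GL(F);\Fl)=\Fl[c_1,c_2,\ldots]$. The splitting $B\GL(F)^+\simeq B\SL(F)^+\times BF^\times$ then gives $H^*(\SL(F);\Fl)=\Fl[c_2,c_3,\ldots]$. By
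Theorem~\ref{stability}, restriction from the stable group to $G(F)$ is an isomorphism in degrees at most $2n$.
\end{proof}

\begin{rem}
If $\ell$ is invertible in $F$, then $c_n$ is non-zero on the diagonal subgroup $\mu_\ell^n\subset\GL_n(F)$ and zero on $\GL_{n-1}(F)$. So
$H_{2n}(\GL_n(F),\GL_{n-1}(F);\Fl)\neq0$, and the range in Theorem~\ref{stability} cannot be improved. In integral terms, the theorem says that
$H_d(\GL_n(F),\GL_{n-1}(F);\bb Z)$ is a $\bb Q$-vector space for $d\leq2n-2$ and is divisible for $d=2n-1$.
\end{rem}

\section{Simply laced groups}\label{laced}

In this final section we carry Corollary~\ref{linear} over to the other simply laced complex groups by induction on Levi subgroups. All chains and
homology groups have coefficients in $\Fl$.

For a connected Lie group $H$ let $\cc D(H)$ be the fibre of $C_*(BH^\delta)\to C_*(BH)$. This map is onto in homology~\cite{Mil}. So Milnor's
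conjecture in degrees at most $d$ says that $\cc D(H)$ is $(d+1)$-connective. By Corollary~\ref{linear}, $\cc D(\SL_2(\bb C))$ is $5$-connective and
$\cc D(\SL_n(\bb C))$ is $7$-connective for $n\geq3$. For a complex torus $\cc D$ vanishes.

Let $G$ be a simply connected, simply laced simple complex group with set of simple roots $\Pi$. For $I\subset\Pi$ let $L_I$ be the standard Levi subgroup,
$G_I$ its derived group and $\St_I$ its Steinberg module. The group $G_I$ is the product of the simply connected groups attached to the components of $I$.

If $X$ is a cube of complexes indexed by the subsets $J\subset I$, its total cofibre $\tcof_JX(J)$ has a filtration whose $p$-th layer is $\bigoplus_{|I\setminus J|=p}X(J)[p]$.
Let $P_J\subset L_I$ be the standard parabolic subgroups. By the Solomon--Tits theorem,
   \begin{equation}\label{tits}
    \tcof_{J\subset I}\bb Z[L_I/P_J]\simeq\St_I[\,|I|\,].
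   \end{equation}
The unipotent radical of $P_J$ is an iterated extension of $\bb Q$-vector spaces, and so it is $\Fl$-acyclic. Therefore
   \begin{equation}\label{steinberg}
    \tcof_{J\subset I}C_*(BL_J^\delta)\simeq C_*(L_I^\delta;\St_I)[\,|I|\,].
   \end{equation}
On the other hand, let $K_J\subset L_J$ be compatible maximal compact subgroups. The homotopy colimit of the spaces $K_I/K_J$, $J\neq I$, is the unit sphere in the Lie algebra of $[K_I,K_I]$.
So $\tcof_{J\subset I}C_*(BL_J)$ is the reduced chain complex of a Thom space, and it is $(\dim G_I)$-connective. Note that $\dim G_I\geq3|I|$.

\begin{lem}\label{levi}
Suppose $\cc D(H)$ is $7$-connective for every simple factor $H\neq\SL_2(\bb C)$ of $G_I$.

$(1)$ For $q\leq6$ the inclusions induce an isomorphism $\bigoplus_iH_q\cc D(G_{\{i\}})\cong H_q\cc D(G_I)$, where $i$ runs over the isolated vertices of $I$.
In particular, $\cc D(G_I)$ is $5$-connective.

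$(2)$ The cofibre of $\cc D(G_I)\to\cc D(L_I)$ is $7$-connective.
\end{lem}

\begin{proof}
(1) For each simple factor $H$ the complex $\cc D(H)$ is $5$-connective, and the reduced chains of $BH$ and $BH^\delta$ are $4$-connective. So the cross terms
in the K\"unneth formula for $\cc D(G_I)$ are $9$-connective.

(2) Let $Z=L_I/G_I$. The homology of $BL_I$ does not change if we pull it back along $BZ^\delta\to BZ$. Hence there is a spectral sequence
$H_p(Z^\delta;H_q\cc D(G_I))\Rightarrow H_{p+q}\cc D(L_I)$, and the cofibre is computed by the columns $p\geq1$. The action of $Z^\delta$ is trivial, because $L_I$ is generated by $G_I$
and its centre. Since $H_1(Z^\delta)=0$, only terms with $p\geq2$ and $q\geq5$ occur.
\end{proof}

\begin{lem}\label{vanishing}
For every $I\subset\Pi$ the complex $C_*(L_I^\delta;\St_I)$ is $\min(3,|I|)$-connective.
\end{lem}

\begin{proof}
Put $r=|I|$. If $r\leq3$, all components of $I$ are of type $A$, and Lemma~\ref{levi} applies to all $J\subset I$. It shows that $\tcof_J\cc D(L_J)$ is $5$-connective. For $r=3$ this
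complex is even $6$-connective, since $H_5\cc D(L_I)$ comes from subgroups $L_{\{i\}}\neq L_I$. As $\tcof_JC_*(BL_J)$ is $3r$-connective, the complex~\eqref{steinberg} is
$2r$-connective. This is the assertion.

For $r\geq4$ we use induction. The restriction of $\St_I$ to $P_J$ is $\Ind_{L_J}^{P_J}\St_J$ (see Reeder~\cite{Re}). Tensoring~\eqref{tits} with $\St_I$ and taking group homology, we obtain
a cube with vertices $C_*(L_J^\delta;\St_J)$ and with $r$-connective total cofibre $C_*(L_I^\delta;\St_I\otimes\St_I)[r]$. For $J\neq I$ we have
$\min(3,|J|)+r-|J|\geq4$. So all layers other than $C_*(L_I^\delta;\St_I)$ are $4$-connective, and the latter is $3$-connective.
\end{proof}

We conclude with the theorem on simply laced groups announced in the introduction.

\begin{thm}\label{exceptional}
Let $G\neq\SL_2(\bb C)$ be a simply connected, simply laced simple complex group; for instance, a group of type $E_6$, $E_7$ or $E_8$. Then
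   $$H_d(BG^\delta;\Fl)\longrightarrow H_d(BG;\Fl)$$
is an isomorphism for all $d\leq6$ and all primes $\ell$.
\end{thm}

\begin{proof}
We show that $\cc D(G)$ is $7$-connective by induction on the rank $r$. Type $A$ is covered by Corollary~\ref{linear}, so we may assume that $r\geq4$ and that
Lemma~\ref{levi} applies to all $I\neq\Pi$.

By~\eqref{steinberg} and Lemma~\ref{vanishing} the complex $\tcof_IC_*(BL_I^\delta)$ is $(r+3)$-connective, while $\tcof_IC_*(BL_I)$ is $3r$-connective. Hence
$\tcof_I\cc D(L_I)$ is $7$-connective. Since $G_\Pi=L_\Pi$, Lemma~\ref{levi}(2) shows that the map $\tcof_I\cc D(G_I)\to\tcof_I\cc D(L_I)$ has an $8$-connective cofibre.
Thus the abutment of the spectral sequence
   $$E^1_{p,q}=\bigoplus_{|\Pi\setminus I|=p}H_q\cc D(G_I)\Longrightarrow H_{p+q}\big(\tcof_I\cc D(G_I)\big)$$
vanishes in degrees at most $6$.

Fix $q\leq6$. By Lemma~\ref{levi}(1), the quotient of the row $E^1_{*,q}$ by its subcomplex $E^1_{0,q}=H_q\cc D(G)$ is a direct sum of complexes indexed by the vertices $i\in\Pi$.
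The $i$-th summand is the complex of the constant cube with value $H_q\cc D(G_{\{i\}})$ on those $I$ which contain $i$ and none of its neighbours. It is acyclic if some vertex $j\neq i$ is not
a neighbour of $i$. Otherwise it is concentrated in degree $p=r-1\geq3$. It is zero if $q\leq4$. Consequently
   $$E^2_{0,q}=H_q\cc D(G),\quad E^2_{1,q}=E^2_{2,q}=0\quad(q\leq6),\qquad E^2_{p,q}=0\quad(p\geq1,\ q\leq4).$$
So no differential hits $E^2_{0,q}$ for $q\leq6$. These groups inject into the abutment, and hence they are zero.
\end{proof}

\end{document}
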